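\documentclass{amsart}
\usepackage{amssymb,enumerate}
\DeclareMathOperator{\en}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OQ}{\overline{\Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The degree of a $\Q$-curve over a cyclotomic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\Q$-curves; isogenies; modular curves; heights; Heegner points}

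\begin{document}

\begin{abstract}
Elkies attached to every $\Q$-curve without complex multiplication a squarefree integer $N$, its degree, and conjectured that $N$ is bounded. We prove unconditionally that $N\le m^c$, with $c$ an absolute constant, if the curve is isogenous to one defined over the $m$-th cyclotomic field. Thus the degree of a strongly modular $\Q$-curve is polynomially bounded in the conductor of its field of definition, and every number field carries $\Q$-curves of only finitely many degrees.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve over $\OQ$ is a \emph{$\Q$-curve} if it is isogenous to each of its conjugates. All $\Q$-curves in this paper are without complex multiplication (CM). By work of Ribet \cite{rib} and Serre's modularity conjecture, now a theorem, they are exactly the non-CM elliptic quotients of the Jacobians $J_1(n)_{\OQ}$. Bruin and Ferraguti \cite{bf} showed that a $\Q$-curve has a \emph{strongly modular} model, one whose $L$-function is a product of $L$-functions of newforms, precisely when it can be completely defined over an abelian number field. This leaves open which $\Q$-curves exist over a given abelian field.

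The basic invariant here is due to Elkies \cite{elk}. For a $\Q$-curve $E$ and $\sigma\in G_\Q$, let $e(\sigma)$ be the squarefree part of the degree of an isogeny $\sigma E\to E$. Then $e\colon G_\Q\to\Q^\times/(\Q^\times)^2$ is a homomorphism, and it depends only on the isogeny class of $E$. Its kernel cuts out a multiquadratic field $K(E)\subseteq\Q(j(E))$. The \emph{degree} $N=N(E)$ is the least common multiple of the $e(\sigma)$. Elkies proved that some curve isogenous to $E$ gives a point
\begin{equation}\label{central}
x\in X_0(N)(K(E))\quad\text{with}\quad \sigma x=w_{e(\sigma)}x\quad\text{for all }\sigma\in G_\Q,
\end{equation}
where the $w_e$ are the Atkin--Lehner involutions. He conjectured that $N(E)$ is bounded. We do not prove this conjecture, but we prove it up to a power of the conductor of $K(E)$.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that $N(E)\le m^c$ for every $\Q$-curve $E$ with $K(E)\subseteq\Q(\zeta_m)$.
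\end{theorem}

The theorem applies to every strongly modular curve over $\Q(\zeta_m)$, whatever the number of its conjugates. It also shows that the $\Q$-curves over any given number field have bounded degree, and that over a quadratic field of discriminant $D$ the degree is at most $|D|^c$. We use Siegel's theorem and do not obtain a value of $c$.

The closest earlier results descend from Mazur's isogeny theorem \cite{maz}. Momose \cite{mom} bounded the prime degrees of isogenies over each quadratic field that is not imaginary of class number one. Under the generalized Riemann hypothesis, Larson and Vaintrob \cite{lv} did so over each field containing no Hilbert class field of an imaginary quadratic field. These methods do not separate CM from non-CM curves, and they leave finiteness open even over $\Q(i)$; see \cite{bd}. Turcas \cite{tur} has deduced a bound in terms of $[K:\Q]$, for isogenies over a number field $K$, from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, made without proofs, of the bound $O([K:\Q]^4)$ for prime degrees. That bound would imply our Theorem \ref{prime} on the individual prime factors of $N(E)$, but would not by itself bound their product polynomially.

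The paper is organized as follows. Section \ref{heights} collects estimates for heights on modular curves that are uniform in the level. In section \ref{smooth} we bound $N(E)$ in terms of $m$ and its largest prime factor $p$. As in the work of Ellenberg \cite{ell} and Le Fourn \cite{lf}, the input is a twisted Jacobian with factors of rank zero; we exploit it through heights, in the manner of Dem'janenko and Manin. For large $p$ the relevant root numbers can all be $-1$, and a different argument is needed. In section \ref{vojta} we prove a version of Vojta's inequality \cite{voj} on $X_1(p)$, strengthened by the diamond operators as in Bombieri's equivariant Thue--Siegel principle \cite{bom}. In section \ref{gram} we study how the height of a point is distributed among the newforms. In section \ref{large} we compare a $\Q$-curve with a Heegner point and finish the proof.

\section*{Notation and conventions}

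We work along sequences of modular curves whose level $M$ tends to infinity. We write $A\lesssim B$ if $A\le M^{o(1)}B$, uniformly in all other data, and $A\ll B$ if $A\le cB$ with $c$ absolute. Heights and arithmetic degrees are absolute and logarithmic. Adelic line bundles are as in \cite{zh2}. We write $G_K$ for the absolute Galois group of $K$, and $\cyc$ for the cyclotomic character modulo $p$.

\section{Heights on modular curves}\label{heights}

In this section $X$ is either $X_0(M)$ with $M$ squarefree, or the curve $X_1(p)$ of pairs $(E,\pm P)$ with $M=p$ prime. Let $g$ be its genus, $J$ its Jacobian, $V$ the degree of $j\colon X\to\mathbb P^1$, and $\xi=j^*(\infty)/V$. We identify a point $y$ with the class of $y-\xi$ in $J(\OQ)\otimes\R$. Cusps then become zero, by the Manin--Drinfeld theorem. We write $\la\ ,\ \ra$ for the N\'eron--Tate pairing and $|\cdot|$ for the associated norm and operator norm.

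For a non-cuspidal point $y$ put $h(y)=h(j(y))$ and $H_y=2+h(y)$. An isogeny of degree $M^{O(1)}$ changes $h(y)$ by $O(\log(MH_y))$. By Siegel's theorem, a CM point of discriminant $M^{O(1)}$ has $H_y\lesssim1$.

Let $\bar F=j^*\overline{\mathcal O}(1)/V$, with the Weil metric, so that $\bar F^2=0$. For a place $v$ of $\Q$, let $g_v$ be the Green function, of mean zero, of the curvature measure of $\bar F$ at $v$. Then
\begin{equation}\label{fibre}
\sum_{y'\in j^*(t)}g_v(y,y')=\log^+|j(y)|_v+\log^+|t|_v-\log|j(y)-t|_v .
\end{equation}
For $y\neq y'$ let $i_v(y,y')$ be the average of $g_v$ over the conjugates of the pair, and put $i=\sum_v i_v$. We extend these symbols linearly to divisors. For $v\nmid M\infty$, the number $i_v\ge0$ is the normalized intersection number on the smooth model. N\'eron's formula and \eqref{fibre} give
\begin{equation}\label{neron}
\la y,y'\ra=\frac{h(y)+h(y')}{V}-i(y,y').
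\end{equation}

For $S\in\en(J_{\OQ})\otimes\R$, let $\bar P_S$ be the canonically metrized $\R$-line bundle on $X\times X$ with height function $\la y,Sy'\ra$. Let $\bar Q_S$ be its restriction to the diagonal $\Delta$. The class of $Q_S$ is $\tr(S)\xi+c_S$, where $\tr$ is the trace on $H_1(J,\R)$ and $c_S$ has degree zero. Let $\mu_v$ be the curvature of $\bar Q_1$ at $v$.

\begin{lemma}\label{green}
Let $v\mid M\infty$. Then:
\begin{enumerate}[i)]
\item $-g_v\ll(\log M)/V$;
\item $\int|g_v(y,\cdot)|\,\mu_v\ll\log M+\log(2+\log^+|j(y)|_v)$;
\item $\int\log^+|j|_v\,\mu_v$ is $O(V\log M)$ for $v=\infty$, and zero otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=\infty$. Up to $O(1/V)$, the function $g_v$ is the Green function of the pull-back of the Fubini--Study metric, which is a fixed multiple of $\int_0^\infty(k_t-1/V)\,dt$ for the heat kernel $k_t\geq0$. The sum of $k_t$ over a fibre of $j$ is the heat kernel of the sphere, so $k_1\ll1$. The Fubini--Study area form is $O(\mu_{\rm hyp})$ and Dirichlet integrals are conformally invariant, so Selberg's bound $\lambda_1\ge3/16$ gives a uniform spectral gap. Hence $|k_t-1/V|\ll e^{-ct}$ for $t\ge1$, and i) follows.

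The measure $\mu_\infty/2$ is the Bergman measure, which on an embedded disc is at most that of the disc. Thus $\mu_\infty\ll\mu_{\rm hyp}$, and $\mu_\infty\ll|dq|^2$ for $|q|\le e^{-4\pi}$, where $q$ is the parameter at any cusp. This gives iii). By i) and \eqref{fibre}, the integral in ii) is dominated by $\log M$ plus the hyperbolic integral over $X(1)$ of the right side of \eqref{fibre}. This gives ii).

Let $v=p$. By \cite{dr}, the reduction graph has two vertices, which carry the curvature of $\bar F$, and $|j|_p\le1$ on it. For $X_0(M)$ there are $\gg V$ edges of length $O(\log p)$. For $X_1(p)$ there are $\gg p$ edges of length $O((\log p)/p)$. So the resistance between the vertices is $O((\log p)/V)$. On the graph, $g_p$ is therefore $O((\log p)/V)$, plus a term between $0$ and $O(\log p)$ when both points lie on one edge. Leaving the graph adds a non-negative term, which vanishes if one point stays on it. Finally, $\mu_p$ is supported on the graph, with mass at most $2$ on each open edge \cite{zh1}.
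\end{proof}

From i) and \eqref{neron} we get a uniform form of Mumford's inequality \cite{mum}:
\begin{equation}\label{mumford}
\la y,y'\ra+\sum_{v\nmid M\infty}i_v(y,y')\lesssim\frac{H_y+H_{y'}}V\qquad(y\ne y').
\end{equation}

A \emph{modular correspondence} of isogeny degree $n$ is an irreducible component of the inverse image in $X\times X$ of the curve of cyclically $n$-isogenous pairs. If $C$ is a sum of these, its two projections have the same degree $\deg C$, and $|C|\le\deg C$. If $\Delta\not\subseteq C$, we write $\Fix C$ for the divisor $C\cap\Delta$. The $q$-expansions of the branches show that a cusp has multiplicity at most $\deg C$ in it.

\begin{proposition}\label{lefschetz}
Let $y$ be non-cuspidal. Then $|y|^2=2g\,h(y)/V+O(M^{o(1)}H_y^{1/2})$. If $y$ is non-CM and $C\not\supseteq\Delta$ is a sum of modular correspondences of degree $M^{O(1)}$, then
\[
i(y,Cy)\lesssim\frac{H_y}{V}(\deg C+\deg\Fix C)+H_y^{1/2}\,|\Fix C|+|C|\log H_y .
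\]
\end{proposition}

\begin{proof}
For an integrable adelic line bundle $\bar Q$ of class $\delta\xi+c$ we have
\[
h_{\bar Q}(y)=\delta\,\frac{h(y)}V-\la y,c\ra+\bar Q\cdot\bar F-\sum_v\int g_v(y,\cdot)\,c_1(\bar Q)_v ,
\]
the integrals being averaged over conjugates. Indeed, this is \eqref{neron} for $\mathcal O(y')$ with its Green metric, and both sides change in the same way with the metric. Take $\bar Q=\bar Q_S$. Since $|S|\bar Q_1\pm\bar Q_S$ is nef, we have $|c_1(\bar Q_S)_v|\le|S|\mu_v$. Since cusps have height zero,
\begin{equation}\label{FQ}
\bar Q_S\cdot\bar F=\frac1V\int\log^+|j|\;c_1(\bar Q_S)_\infty .
\end{equation}
Good places contribute nothing, so Lemma \ref{green} gives
\[
\la y,Sy\ra=\tr(S)\,h(y)/V-\la y,c_S\ra+O(M^{o(1)}|S|\log H_y).
\]
For $S=1$, the class $c_S$ is that of the canonical divisor. It is a combination of $\lesssim1$ elliptic points with bounded coefficients. Applying the formula to these points gives $|c_1|\lesssim1$, and the first claim follows. For $S=C$, the class of $Q_S$ is $2(\deg C)\xi-\Fix C$, and we conclude by \eqref{neron}.
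\end{proof}

For the rest of this section $X=X_0(M)$. Let $\sT_n$ send $(E,B)$ to the sum of the $(E',B')$ over all isogenies $E\to E'$ of degree $n$ and all $B'$ containing the image of $B$. It has degree $O_\epsilon(n^{1+\epsilon})$, and it is the usual Hecke operator if $(n,M)=1$. For $p\mid M$, sorting the isogenies by their position in the tree at $p$ gives
\[
\sum_k\sT_{p^k}t^k=\frac{1+w_pt}{1-t^2}\Bigl(\frac1{1-U_pt}+\frac1{1-w_pU_pw_pt}-1\Bigr).
\]
This equals $(1+w_pt)^{-1}$ on $p$-new forms, and $(1+pw_pt)/(1-a_pt+pt^2)$ on $p$-old ones. Now $S_2(\Gamma_0(M))$ has a basis of Atkin--Lehner eigenforms $\tilde f=\sum_{r\mid M/M_f}\pm rf(r\tau)$, with $f$ new of level $M_f$ and $a_1(\tilde f)=1$. The computation says that
\begin{equation}\label{eigen}
\sT_n\tilde f=a_n(\tilde f)\tilde f\qquad\text{for all }n.
\end{equation}

\begin{lemma}\label{fixed}
Let $r\mid M$ and $n\le M^{O(1)}$, and let $C$ be $w_r\sT_n$ with its diagonal components removed. Then $\deg\Fix C\lesssim n+\sqrt{rn}$. If $n\le M$, the same bound holds for $|\Fix C|^2$.
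\end{lemma}

\begin{proof}
The cusps contribute $\lesssim n$. Any other fixed point has a non-scalar endomorphism of degree $rn$ and trace divisible by $r$. There are $O(1+\sqrt{n/r})$ such traces, and each accounts for $\lesssim\sqrt{rn}$ points by the class number bound. Each point has multiplicity $\lesssim1$ and height $\lesssim1$. The last claim now follows from \eqref{mumford}.
\end{proof}

\begin{lemma}\label{fricke}
Let $y,y'$ be non-cuspidal, with $y$ non-CM, and put $H=H_y+H_{y'}$. Let $I_n$ be the sum of $\sum_v|i_v(y,y'')|$ over the points $y''\neq y$ of $\sT_ny'$.
\begin{enumerate}[i)]
\item If $Y\lesssim M^{1/2}$, then $\sum_{n\le Y}I_n\lesssim HM^{1/4}$.
\item If $y'=y$ and $Y=M^{2/3}$, then $\sum_{n\le Y}I_n\lesssim HM^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $Y\ge M^{1/2}$. By \eqref{eigen}, the transformation law of the $\tilde f$ under $w_M$ at $\tau=i/Y$ gives
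\[
\sum_n e^{-2\pi n/Y}\,\sT_ny'+\frac{Y^2}M\sum_ne^{-2\pi nY/M}\,w_M\sT_ny'=0\quad\text{in }J(\OQ)\otimes\R .
\]
Terms with $n>M^2$ are negligible. The others form an effective $\R$-divisor of degree $\lesssim Y^2$. The degrees of the isogenies from $y'$ to $y$ lie in one square class. So the multiplicity of $y$ in this divisor is $\lesssim M^{1/4}$ in case i). In case ii) it is $\lesssim M^{1/3}$, because the second sum contains $y$ only for $M\mid n$. Pair the relation with $y$, and use \eqref{neron}, Lemma \ref{green} i) and $|y|^2\lesssim H$.
\end{proof}

\section{Degrees without large prime factors}\label{smooth}

The goal of this section is to reduce Theorem \ref{main} to a statement about primes.

\begin{theorem}\label{smooththm}
There is an absolute constant $c$ such that $N(E)\le(mP)^c$ whenever $K(E)\subseteq\Q(\zeta_m)$ and all prime factors of $N(E)$ are at most $P$.
\end{theorem}

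Suppose not. Then there is a sequence of points $x$ as in \eqref{central} with $N\to\infty$ and $mP\le N^{o(1)}$. Put $H=H_x$.

\begin{lemma}\label{lower1}
We have $H\gtrsim N^{2/3}$.
\end{lemma}

\begin{proof}
Let $Y=N^{2/3}$. By Linnik's theorem there are $\gtrsim Y$ primes $\ell\le Y/4$ with $\ell\equiv1\bmod m$ and $\ell\nmid N$. At a place above $\ell$, the point $x$ reduces to some $\bar x\in X_0(N)(\F_\ell)$. If $\bar x$ is a cusp, then $\bar x\in\sT_n\bar x$ for all $n$ prime to $N$. Otherwise let $\pi$ be its Frobenius endomorphism. Then $\bar x\in\sT_n\bar x$ for $n=\deg(a+\pi)$ and all integers $0\le a\le\sqrt Y/2$. In both cases we obtain $\gtrsim\sqrt Y$ non-squares $n\le Y$. For each of them $x\notin\sT_nx$ and $i_\ell(x,\sT_nx)\gtrsim1$. Lemma \ref{fricke} ii) gives $Y^{3/2}\lesssim HN^{1/3}$.
\end{proof}

Fix a prime $p\mid N$. For $e\mid N$ put $\varepsilon(e)=-1$ if $p\mid e$, and $\varepsilon(e)=1$ otherwise. Then $\chi_p(\sigma)=\varepsilon(e(\sigma))$ is a quadratic character, which we view as a Dirichlet character of conductor $q\mid m$.

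\begin{proposition}\label{sign}
Let $M\mid N$ be prime to $m$, with $N/M\le N^{o(1)}$. Then $\chi_p(-M)=\varepsilon(M)$ for large $N$.
\end{proposition}

\begin{proof}
Write $\chi=\chi_p$, and suppose that $\chi(-M)=-\varepsilon(M)$. Let $y_e$ be the image of $w_ex$ in $X_0(M)$, and put
\[
D=\sum_{e\mid N}\varepsilon(e)y_e,\qquad S=\sum_n\frac{\chi(n)}n\,e^{-2\pi n/(q\sqrt M)}\,\sT_n .
\]
Then $\sigma D=\chi(\sigma)D$ and $w_MD=\varepsilon(M)D$. If $w_M\tilde f=\varepsilon(M)\tilde f$, the functional equation of $\tilde f\otimes\chi$ has sign $+1$. So $S$ acts on $\tilde f$ by $\frac12L(\tilde f\otimes\chi,1)$, a multiple of $L(f\otimes\chi,1)$. When this value is non-zero, the $f$-part of $D$ vanishes by the theorem of Kolyvagin and Logachev \cite{kl}. Hence $SD=0$.

We contradict this by evaluating $\la D,SD\ra$. Only $n\lesssim\sqrt M$ matters. Put $r=ee'/(e,e')^2$. The point $y_e$ occurs in $\sT_ny_{e'}$ exactly when $n=rk^2$, and then once. By Proposition \ref{lefschetz} and Lemma \ref{lower1}, these occurrences contribute
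\[
\frac{2g\,h(x)}V\Biggl(\sum_{e\mid N}1\cdot\sum_{k\geq1}\frac{\chi(k)^2}{k^2}\cdot\prod_{\ell\mid N}\Bigl(1+\frac{\varepsilon(\ell)\chi(\ell)}\ell\Bigr)+O(M^{-1/5})\Biggr)\gtrsim H .
\]
By \eqref{neron}, the remaining points contribute $\lesssim HM^{-1/2}+\sum_{n\lesssim\sqrt M}I_n/n$ in absolute value for each of the $\lesssim1$ pairs $(y_e,y_{e'})$. By Lemma \ref{fricke} i), the terms with $n>M^{3/10}$ sum to $\lesssim HM^{-1/20}$.

Let $n\le M^{3/10}$. Write $r=r_1r_2$ with $r_2=(r,M)$, so that $r_1\lesssim1$. Then $\sT_ny_{e'}$ is part of the divisor $w_{r_2}\sT_n\sT_{r_1}y_e$. Expand $\sT_n\sT_{r_1}$ by the Hecke relations, and apply Proposition \ref{lefschetz} and Lemmas \ref{green} i) and \ref{fixed}. This gives
\[
I_n\lesssim H\sqrt{n/M}+H^{1/2}(Mn)^{1/4}+n\log H .
\]
So these terms sum to $\lesssim HM^{-7/20}+H^{1/2}M^{13/40}$, which is $\lesssim HM^{-1/120}$ by Lemma \ref{lower1}. Thus $\la D,SD\ra>0$.
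\end{proof}

\begin{proof}[Proof of Theorem \ref{smooththm}]
Let $N'$ be the largest divisor of $N$ prime to $6m$. For large $N$ it has at least two prime factors. Let $p\mid N'$. Proposition \ref{sign} for $M=N'$ and $M=N'/p$ gives $\chi_p(p)=-1$. So a Frobenius element at $p$ sends $x$ to $w_ex$ with $p\mid e$.

Frobenius preserves the two components of $X_0(N)_{\F_p}$, while $w_e$ exchanges them. Hence $x$ retracts to the midpoint of an edge of the reduction graph. As $K(E)$ is unramified at $p$, the corresponding node has even thickness. By \cite{dr}, it is a supersingular curve with an automorphism of order $4$ preserving a cyclic subgroup of order $N/p$. Therefore $p\equiv3\bmod4$, and every other prime factor of $N'$ is $1\bmod4$. This cannot hold for two different primes $p$.
\end{proof}

\section{A Vojta inequality on $X_1(p)$}\label{vojta}

From now on $X=X_1(p)$, so that $V=(p^2-1)/2$. Let $\fe_0$ be the average of the diamond operators $\la\alpha\ra$. Put $\fe=1-\fe_0$ and $\T=\fe\,(\en_\Q(J)\otimes\R)$. An element $T\in\T$ is a family of eigenvalues $T_f$, with $T_{\bar f}=\overline{T_f}$, indexed by the newforms $f$ of level $p$ with non-trivial character \cite{rib2}. For endomorphisms $S,T$ of $J_{\OQ}$ put $(S,T)=\frac12\tr(ST^\dagger)$ and $\|T\|^2=(T,T)$, where $\dagger$ is the Rosati involution. On $\T$ this pairing is $\sum_fS_f\overline{T_f}$.

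Let $F_1,F_2$ be the two pull-backs of $F$ to $X\times X$. For a curve $C$ with $d_i=C\cdot F_i$ we have $P_T\cdot C=2(T,C)$ and $C^2=2d_1d_2-2\|C\|^2$.

For $p\nmid n$ let $\sC_n$ be the correspondence of cyclic $n$-isogenies. Let $\cH$ be the set of those curves $\la\alpha\ra\sC_nU_p^k$ and their transposes that have degree at most $V$.

\begin{lemma}\label{curves}
Let $C\subset X\times X$ be an irreducible curve that is not a fibre.
\begin{enumerate}[i)]
\item If $C$ is not modular, then $\|C\|^2\ll d_1d_2$.
\item If $C\notin\cH$ is modular of degree at most $V$, then $C$ is orthogonal to $\T$.
\item If $C,C'\in\cH$ are distinct, then $(\fe C,C')\lesssim\deg C\deg C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The adjunction and Hurwitz formulae give $\|C\|^2\le d_1d_2+g\min(d_1,d_2)$. So it suffices to show that $C$ is modular if $d_1,d_2\le cV$ with $c$ small. Following an idea of \cite{cu}, we make $C$ commute with a Hecke correspondence.

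Put $R_k=\la2\ra^{-k}\sC_{4^k}$. The eigenvalue of $R_1$ on a newform depends only on the projective image of Frobenius at $2$. No weight two newform of level $p$ has CM, so two of them have geometrically isogenous abelian varieties only if they are twists up to conjugation \cite{rib2}. Hence $R_1$ is central in $\en(J_{\OQ})$. The divisors $(CR_1-R_1C)(y-y')$ are thus principal, and their positive parts have degree $O(cV)$. The gonality of $X$ is $\gg V$ \cite{abr}, so they vanish. Therefore $C$ commutes as a correspondence with $R_1$, and hence with all $R_k$.

Let $y$ have CM by a maximal order in which $2$ splits. Then $y\in R_ky$, so $Cy\le R_kCy$, for infinitely many $k$. Every non-cuspidal point of $Cy$ thus receives cyclic isogenies of two different degrees from a single curve, and has CM. So $C$ has infinitely many CM points, and is modular by Andr\'e's theorem \cite{and}.

ii) By the Iwahori--Bruhat decomposition, $C$ is a member of $\cH$ composed with a Fricke involution $w_\zeta$. Its Galois conjugates are all the curves $\la\alpha\ra C$. For $T\in\T$ we get $(T,C)=(T,\fe_0C)=0$.

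iii) Since $C\cdot C'\ge0$, we have $(C,C')\le\deg C\deg C'$. It remains to bound $-\tr(CC'^\dagger)$ on $J_0(p)$. If $U_p$ does not occur, use Lemma \ref{fixed} and the Lefschetz formula. If it does, the trivial bound suffices, because $U_p$ has degree $p$ and has norm $1$ on $J_0(p)$.
\end{proof}

Call $(a,b,T)$ \emph{admissible} if $a,b>0$, $T\in\T$, and
\[
ab\ge c_0\|T\|^2,\qquad|(T,C)|\le\tfrac14(a+b)\deg C\quad\text{for all }C\in\cH .
\]
We fix the absolute constant $c_0$ so large that, by the lemma and its proof, both classes $\frac12(aF_1+bF_2)\pm P_T$ are then nef.

The canonical metrics on such classes need not be semipositive. The next lemma shows that positivity along the fibres of one projection is enough. Its archimedean part combines the convexity argument of Feng, Liu and Wan \cite{flw} with Berman's approximation of envelopes \cite{ber}.

\begin{lemma}\label{mink}
Let $\bar L=a\bar F_1+b\bar F_2+\bar P_T$, with $a,b$ and $T\in\T$ rational, and suppose that $L$ is ample. Then, for the supremum norms and $k$ sufficiently divisible,
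\[
\limsup_{k\to\infty}\,6k^{-3}\,\widehat{\deg}\,H^0(X\times X,kL)\ge\bar L^3 .
\]
\end{lemma}

\begin{proof}
Moriwaki's theorem \cite[Theorem B]{mor} states that $\widehat{\rm vol}(\bar{\mathcal L})\ge\bar{\mathcal L}^3$ on a generically smooth projective arithmetic threefold under three conditions: $\mathcal L_\Q$ is nef; the curvature is semipositive; and, for some ample $\mathcal A$ and every $n$, one has $\log\#H^{2i}(k(n\mathcal L+\mathcal A))=o(k^3)$ for $i>0$. Applied after multiplying the norms by a small constant, it yields the inequality of the lemma.

The abelian variety $\fe J$ has potentially good reduction everywhere \cite[V.3.2]{dr}. So over some number field $\bar L$ comes from a model $\mathcal X\times\mathcal X$, on which $P_T$ is numerically trivial along the fibres of the first projection. Thus $n\mathcal L+\mathcal A$ is ample relative to $\mathcal X$, and its high powers have no cohomology in degrees $\ge2$.

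It remains to treat an archimedean place. After a small perturbation, $\bar F$ has a smooth positive curvature form $\omega_0$. Then the weight $\phi$ of $\bar L$ has positive curvature on each fibre $\{y\}\times X$. Let $\mathcal E$ be the energy, with derivative $\int\dot\phi\,(dd^c\phi)^2$. It suffices to find, for each $\delta>0$, a positively curved weight $\psi\le\phi+\delta$ with $\mathcal E(\psi)\ge\mathcal E(\phi)-\delta$.

Let $\psi$ be any positively curved weight. On each fibre, join $\psi$ to $\phi$ by Chen's $\epsilon$-geodesic \cite{chen}, the unique smooth solution of $(\ddot\phi_t-|\nabla\dot\phi_t|^2)\,dd^c\phi_t=\epsilon\omega_0$. It depends smoothly on $y$, by the implicit function theorem. Let $u,v$ be coordinates on the two factors, and write $t=\operatorname{Re}s$. Up to a positive constant, $\mathcal E(\phi_t)''$ is the integral of the determinant of the complex Hessian in $(s,u,v)$. If $(c_{\cdot\cdot})$ is the Schur complement of $\phi_{v\bar v}$, this determinant is
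\[
\phi_{v\bar v}\,(c_{s\bar s}c_{u\bar u}-|c_{s\bar u}|^2)\le\phi_{v\bar v}\,c_{s\bar s}\,\phi_{u\bar u}.
\]
Hence $\mathcal E(\phi_t)''\ll\epsilon\int dd^c\phi_t\wedge\mathrm{pr}_2^*\omega_0=\epsilon a$. Moreover $\dot\phi_0\le\phi-\psi$, since $\ddot\phi_t\ge0$. Letting $\epsilon\to0$, we obtain
\[
\mathcal E(\phi)-\mathcal E(\psi)\le\int(\phi-\psi)\,(dd^c\psi)^2 .
\]
By the Aubin--Yau theorem we may choose $\psi$ with $(dd^c\psi)^2=e^{\beta(\psi-\phi)}\Omega$, for a fixed volume form $\Omega$. The right side is then at most $O(1/\beta)$, and $\psi\le\phi+O(1/\beta)$ by the maximum principle. Take $\beta$ large.
\end{proof}

\begin{theorem}\label{vojtathm}
Fix $\delta>0$, and let $(a,b,T)$ be admissible. Let $y$ and the distinct points $y_1,\dots,y_d$ have $j\neq0,1728,\infty$, with $H_y\le H$ and $H_{y_i}\le H'$. Suppose that
\[
t_0:=\Bigl(\frac{(a+b)\|T\|^2HH'}{p^3d}\Bigr)^{1/3}\le p^{-\delta}\min\Bigl(\frac{aH}p,\frac{bH'}d\Bigr).
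\]
Then $\min_i\la y,Ty_i\ra\lesssim(aH+bH')/V+t_0$.
\end{theorem}

\begin{proof}
Put $\bar L^\pm=a\bar F_1+b\bar F_2\pm\bar P_T$. We only use open conditions, so we may assume that the data are rational and $T\ne0$.

\emph{Step 1: the volume.} For roots of unity $\zeta,\zeta'$, the average height of $\bar L^\pm$ on $j^*(\zeta)\times j^*(\zeta')$ is zero. So points of height $\le0$ are Zariski dense. Evaluating at them shows that every subspace of $H^0(kL^\pm)$ has arithmetic degree at most $o(k^3)$. By Lemma \ref{mink}, $(\bar L^+)^3\le0$. The terms odd in $T$ cancel in $(\bar L^+)^3+(\bar L^-)^3$, and $\bar F^2=0$. With the Faltings--Hriljac formula on the fibres, this gives
\[
(\bar L^-)^3\ge6(a\bar F_1+b\bar F_2)\cdot\bar P_T^2=-6(a+b)\,\bar F\cdot\bar Q_{TT^\dagger}.
\]
By \eqref{FQ}, $\bar F\cdot\bar Q_{TT^\dagger}=\frac2V\sum_f|T_f|^2\int\log^+|j|\,\mu_f$, where $\mu_f$ is the probability measure on $X_0(p)$ proportional to $|f\,d\tau|^2$. The function $\log^+|j|$ is bounded outside the horoballs $\operatorname{Im}\tau>1$ and $w_p(\operatorname{Im}\tau>1/p)$, and is $O(p\operatorname{Im}\tau)$ on them. The Petersson square of $f$ is $\gtrsim p$ \cite{hl}. So Parseval's formula gives $\int\log^+|j|\,\mu_f\lesssim\sum_n|a_n(f)|^2n^{-2}e^{-n/p}\lesssim1$. Hence
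\begin{equation}\label{cost}
-(\bar L^-)^3\lesssim(a+b)\|T\|^2/V .
\end{equation}

\emph{Step 2: discs.} At every place $v$, the function $j$ identifies a neighbourhood of $y$ with the open disc about $j(y)$ of radius
\[
r_v=\kappa_v\min(1,|j(y)|_v,|j(y)-1728|_v).
\]
For $v\nmid6p\infty$ we can take $\kappa_v=1$, by tameness. For $v\mid6p$ we can take $\kappa_v=p^{-O(1)}$, by \cite[Theorem 3.1]{dw}. For $v\mid\infty$ we take $\kappa_v=p^{-2}$. The normalized sum $\sum_v\log r_v^{-1}$ is at most $\kappa H$, with $1\le\kappa\lesssim1$. The same holds for the $y_i$, with $H'$, and for all diamond translates.

On a product of two such discs, $\bar L^-$ has a trivialization of constant norm if $v$ is finite. If $v$ is infinite, it has one whose logarithmic norm varies by $O((a+b)/V)$. Indeed, the Bergman bound shows that the weight of $\bar P_T$ is pluriharmonic up to $O(\kappa_v^2\|T\|)$ there.

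\emph{Step 3: jets.} Fix $0<\epsilon<\delta$, and put $t_1=p^\epsilon t_0$, $I=t_1/(\kappa H)$ and $I'=t_1/(\kappa H')$. Consider the $(p-1)d/2$ points $(\la\alpha\ra y,\la\alpha\ra y_i)$. Sections of $kL^-$ surject onto the jets of bidegree less than $(kI,kI')$ at these points, for $k$ large. To see this, restrict first to the $kI$-fold fibres over the $\la\alpha\ra y$, using Kodaira vanishing and $pI<a$. Then use $dI'<b$ on each fibre.

Suppose that $\la y,Ty_i\ra\ge3t_1+c(aH+bH')/V$ for all $i$, with $c$ large. Since $T$ commutes with the diamond operators, the same holds at all our points. Filter the jets by monomials. By Step 2 and Cauchy's inequalities, each graded piece contributes at most $k(-3t_1+I\kappa H+I'\kappa H')=-kt_1$ to the arithmetic degree. The kernel contributes at most $o(k^3)$. So Lemma \ref{mink} gives
\[
-(\bar L^-)^3\gg pd\,II't_1\gtrsim p^{3\epsilon}(a+b)\|T\|^2/V,
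\]
which contradicts \eqref{cost} for large $p$.
\end{proof}

\section{The distribution of heights among newforms}\label{gram}

Extend $\la\ ,\ \ra$ to a Hermitian form on $J(\OQ)\otimes\C$, and write $y_f$ for the $f$-component of $y$. Define $\gamma(y,y')\in\T$ by $\gamma(y,y')_f=\la y_f,y'_f\ra$. Then $(\gamma(y,y'),T)=\la y,Ty'\ra$ for $T\in\T$. For a correspondence $C$ defined over $\Q$ we have
\begin{equation}\label{gammaC}
(\gamma(y,y'),C)=\la y,Cy'\ra-\la\fe_0y,C\fe_0y'\ra .
\end{equation}
By \eqref{mumford}, the average $D$ of $k\le V$ distinct points with $H_y\le H$ satisfies $|D|^2\lesssim H/k$. In particular $|\fe_0y|^2\lesssim H_y/p$.

To verify admissibility we need a bound for greatest common divisors. We obtain it from an interpolation determinant of theta functions.

\begin{lemma}\label{gcd}
Let $y\ne y'$ be non-cuspidal non-CM points, and let $H\ge\max(H_y,H_{y'},p^{2/3})$. Then $i(y,y')\lesssim Hp^{-1/3}$.
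\end{lemma}

\begin{proof}
Write $y=(E,P)$ and $y'=(E',P')$. Let $\Gamma$ be the group generated by $(P,P')$, let $\Theta$ be the product polarization of $E\times E'$, and let $s$ be an even integer close to $p^{1/3}$.

\emph{Case 1: some effective divisor $D$ numerically equivalent to $s\Theta$ contains $\Gamma$.} Let $D'$ be the sum of the components of $D$ that are not $\Gamma$-stable. Since $D\cdot\Theta=2s<p$, each component of $D'$ meets some translate of $D'$ under $\Gamma$ properly. If $D-D'$ missed $\Gamma$, all these translates would contain $\Gamma$, giving $p\le D'^2\le2s^2$, which is false. So a $\Gamma$-stable component $A$ contains $\Gamma$. Now $p\mid A^2$ and $A^2\le2s^2$, so $A$ is an elliptic curve.

Its projections have degrees $e,e'$ with $e+e'\le2s$. Hence $k\varphi(P)=eP'$ for a cyclic isogeny $\varphi$ of degree $n$, where $k^2n=ee'\le s^2$. This equation defines a curve $C=\la\alpha\ra\sC_n\neq\Delta$ with $y'\in Cy$. A non-cuspidal fixed point of $C$ would have a non-zero endomorphism $k\varphi\mp e$ of degree $O(s^2)$ killing a point of order $p$, which is impossible. So $\Fix C$ is cuspidal, of degree $\lesssim pn$. Also $|C|\lesssim\sqrt n$ by Weil's bound. Proposition \ref{lefschetz} and Lemma \ref{green} i) give $i(y,y')\lesssim Hs^2/p+s\log H$, as required.

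\emph{Case 2: there is no such divisor.} Write $\mathbf e(t)=e^{2\pi it}$. For $r\in\Z/s\Z$ and $\mathbf u=(u,u')\in\R^2$ put
\[
\theta_r(\tau,\mathbf u)=\sum_{k\in\Z+r/s}\mathbf e\bigl(s\bigl(\tfrac12(k+u)^2\tau+ku'+\tfrac12uu'\bigr)\bigr).
\]
Points of $Y_1(p)$ are given by pairs $(\tau,\mathbf u)$, with torsion point $z=u\tau+u'$. By assumption, there are $s^2$ integers $a$ such that
\[
\Psi=\det\bigl(\theta_r(\tau,a\mathbf u)\,\theta_{r'}(\tau',a\mathbf u')\bigr)_{(r,r'),\,a}
\]
does not vanish at $(y,y')$. The vector $(\theta_r)_r$ transforms with weight $1/2$ under the Weil representation, which has finite image. So for some integer $\kappa>0$, the function $\Phi=(\Psi/(\eta(\tau)\eta(\tau'))^{s^2})^{24\kappa}$ is regular on $Y_1(p)^2$. Its expansions at all pairs of cusps have algebraic integer coefficients. Hence it is integral over $\overline\Z[j,j']$, and
\[
\log|\Phi|_v\le\kappa s^2\bigl(\log^+|j|_v+\log^+|j'|_v\bigr)
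\]
at all finite places. At infinite places this holds up to $O(\kappa s^2\log s)$, because all conjugates of the series $\theta_r$ are bounded on the fundamental domain.

We claim that $\Psi$ vanishes to order $\gg s^3$ along $\Delta$. Fix $\tau$. Up to a common factor, the products $\theta_r\,\partial_\tau^k\theta_{r'}$ with $k\le l$ are polynomials in $u$ of degree at most $2l$. Their coefficients are holomorphic in $z$, and the products have the quasi-periodicity of level $2s$. The leading coefficient of any such polynomial is a theta function of level $2s$. So these products span a space of dimension at most $2s(2l+1)$. Expanding the rows of $\Psi$ in powers of $\tau'-\tau$, we find that its order is at least $\sum_{l\geq0}\max(0,s^2-2s(2l+1))\gg s^3$.

Now view $\Phi(\cdot,y')$ as a section of $j^*\mathcal O(\kappa s^2)$. It has $\kappa s^2V$ zeros, of which $\gg\kappa s^3$ are at $y'$. Apply the Poisson--Jensen formula at each place, bounding the other zeros by Lemma \ref{green} i). The product formula for $\Phi(y,y')$ gives $s\cdot i(y,y')\ll H+\log p$.
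\end{proof}

\begin{proposition}\label{equi}
Let $y,y'$ be non-cuspidal non-CM points with $H_y=H_{y'}=H\gtrsim p^{3/4}$. If no member of $\cH$ passes through $(y,y')$, put $\gamma_0=0$. If $C\in\cH$ does, put $\gamma_0=2h(y)\,\fe C/(V\deg C)$. Then
\[
\|\gamma(y,y')-\gamma_0\|\lesssim p^{-1/48}H/p .
\]
\end{proposition}

\begin{proof}
At most one branch of a modular correspondence passes through a non-CM pair. By \eqref{gammaC}, Proposition \ref{lefschetz} and Lemma \ref{gcd}, there is $A=Hp^{-1/3+o(1)}$ such that
\[
(\gamma(y,y'),C')=\mathbf 1_{C'=C}\cdot2g\,h(y)/V+O(A\deg C')\qquad\text{for all }C'\in\cH .
\]
If $C$ exists, let the pair move on $C$ with height tending to infinity, keeping $p$ fixed. The estimate persists, and $\gamma(y,y')/h(y)$ tends to $2\fe C/(V\deg C)$ by the height machine. So the same estimate holds for $\gamma_0$.

Thus $T=\gamma(y,y')-\gamma_0$ satisfies $|(T,C')|\ll A\deg C'$. The triple $(a,a,T)$ is then admissible for some $a\asymp\max(A,\|T\|)$. Since $\|T\|^2=\la y,Ty'\ra+O(AH/V)$, Theorem \ref{vojtathm} with $d=1$ gives
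\[
\|T\|^2\lesssim aH/V+(a\|T\|^2H^2)^{1/3}/p .
\]
This excludes $\|T\|\ge A$. So $a\asymp A$, and $\|T\|^2\lesssim AH/p^2+(AH^2/p^3)^{1/2}\lesssim p^{-1/24}(H/p)^2$.
\end{proof}

We turn to CM points. Let $L$ be an imaginary quadratic field of class number $h_L$, and let $\fp$ be a prime of $L$ above $p$. We consider $z=(E_0,P_0)$, with $P_0\in E_0[\fp]$, in two situations.
\begin{enumerate}[I.]
\item The discriminant of $L$ is $\lesssim1$ in absolute value, $p$ splits in $L$, and $\en E_0=\Z+2\mathcal O_L$.
\item We have $p\equiv3\bmod4$, $L=\Q(\sqrt{-p})$ and $\en E_0=\mathcal O_L$.
\end{enumerate}
In both, $j(z)\neq0,1728$, and $z$ is defined over the ray class field modulo $2\fp$. For a character $\chi$ of $G_L$, let $y_{f,\chi}$ be the $\chi$-component of $y_f$. Let $V_f$ be the $f$-part of the Tate module of $J$, and let $L(s,f,\chi)$ be the $L$-function of $V_f|_{G_L}\otimes\chi^{-1}$, with centre $1/2$.

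\begin{proposition}\label{heegner}
Suppose that $z_{f,\chi}\ne0$. Then:
\begin{enumerate}[i)]
\item the $(f,\chi)$-component of $J(\OQ)\otimes\C$ has dimension one;
\item $|z_{f,\chi}|^2\lesssim|L'(\frac12,f,\chi)|/(Vh_L)$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) Nekov\'a\v r \cite[Theorem 3.2]{nek} proves this for any CM point and any non-CM simple factor of the Jacobian, on a Shimura curve whose level group contains the centre. We reduce to that case by twisting. The character $\omega_f$ of the diamond operators is even, so $\omega_f=\psi^2$ with $\psi$ a character modulo $p$. The $\Q$-scheme $X_{\Q(\zeta_p)}$ is a modular curve. Its Jacobian contains the twist of the $f$-part of $J$ by $\psi^{-1}$, on which the centre acts trivially. Apply the theorem to the image of $(z,\zeta_p)$ in the quotient by the centre.

ii) We use the Gross--Zagier formula \cite[Theorem 1.2]{yzz}. Up to powers of $L(1,\chi_L)=p^{o(1)}$ and an absolute constant, it reads
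\[
|z_{f,\chi}|^2=\frac{L'(\frac12,f,\chi)}{Vh_L\,L(1,\operatorname{ad}f)}\prod_\ell\alpha_\ell .
\]
Here $\chi_L$ is the quadratic character of $L$. The factor $\alpha_\ell$ is the normalized integral over $L_\ell^\times/\Q_\ell^\times$ of $\chi_\ell^{\pm1}$ times the matrix coefficient of a unit newvector, the maximal compact subgroup having volume one. It equals $1$ unless $\ell\mid2p\operatorname{disc}L$.

In the remaining cases $\alpha_\ell=O(1)$. This is trivial if the torus is compact. For $\ell=2$ it follows from temperedness, the conductor of the order being bounded. For $\ell=p$ in situation I, the torus is diagonal in the basis defining the newvector, and the coefficient at $\operatorname{diag}(p^k,1)$ has modulus $p^{-|k|/2}$. Finally, $L(1,\operatorname{ad}f)\gtrsim1$ by \cite{hl}.
\end{proof}

\section{Large prime factors of the degree}\label{large}

Together with Theorem \ref{smooththm}, the following result proves Theorem \ref{main}.

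\begin{theorem}\label{prime}
There is an absolute constant $c$ such that $p\le m^c$ whenever $K(E)\subseteq\Q(\zeta_m)$ and $p$ is a prime dividing $N(E)$.
\end{theorem}

Suppose not, and take a sequence with $p\to\infty$ and $m\le p^{o(1)}$. Choose $E$ over $K=K(E)$ as in \eqref{central}. Let $B$ be its subgroup of order $p$, and let $\lambda$ be the character of $G_K$ on $B$. Let $K_p\subseteq K$ be the quadratic field of $\chi_p$. By \eqref{central}, each conjugate $\lambda^\sigma$ equals $\lambda$ up to sign if $\sigma\in G_{K_p}$, and $\cyc/\lambda$ up to sign otherwise. We first adapt Momose's classification of isogeny characters \cite{mom}, with polynomial dependence on $m$.

\begin{lemma}\label{types}
For large $p$ we have $\lambda^{24}=\lambda_1^{24}$ on $G_{K_1}$, where one of the following holds.
\begin{enumerate}[I.]
\item The field $L=K_p$ is as in situation {\rm I}, $K_1=K(j(E_0))$, and $\lambda_1$ is the character of $E_0[\fp]$, for a suitable $\fp$.
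\item We have $p\equiv3\bmod4$, the field $K_1$ is the compositum of $K$ and the Hilbert class field of $K_p$, and $\lambda_1=\cyc^{(p+1)/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G_{K_p}$ acts projectively on $E[p]$, through the isogenies $\sigma E\to E$, and it preserves $B$. So $\theta=\lambda^2/\cyc$ extends to a character of $G_{K_p}$. By \cite{maz,mom}, $\lambda^{12}$ is unramified outside $p$. On inertia above $p$ it equals $\cyc^a$ with $a\in\{0,4,6,8,12\}$, and $a=6$ forces $p\equiv3\bmod4$. Since $K/K_p$ has exponent at most $2$, the character $\theta^{12}$ is unramified outside $p$. On inertia at $\fp$ and $\bar\fp$ it equals $\cyc^{\pm b}$, with opposite signs and $b\in\{0,4,12\}$. If $b=0$, we are in case II.

Let $b\neq0$. Then $p$ splits in $K_p$, and $\theta^{12}((\alpha))\equiv(\alpha/\bar\alpha)^{b}\bmod\fp$ for a suitable $\fp$. The class number and regulator of $K_p$ are $m^{O(1)}$. By Linnik's theorem and the box principle, there are primes $v,v'$ of $K_p$, over distinct primes $\ell,\ell'\equiv1\bmod m$ of size $m^{O(1)}$, such that $v/v'=(\alpha)$ with $h(\alpha)\ll\log m$.

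Now $\theta^{12}(v)$ is the reduction of a number $t_v$. It is $\ell^{\pm12}$ in the potentially multiplicative case, and $(\pi/\bar\pi)^{12}$ for a Frobenius $\pi$ of norm $\ell$ otherwise. The difference $t_v/t_{v'}-(\alpha/\bar\alpha)^b$ has degree at most $8$ and height $o(\log p)$, and it vanishes modulo a prime above $p$. So it is zero. Thus $t_v$ has valuation $b$ above $v$ and $-b$ above $\bar v$. This forces $b=12$ and $K_p=\Q(\pi)$, which is imaginary. Case I now follows from the theory of complex multiplication.
\end{proof}

The field $K_1$ is Galois over $\Q$, and abelian over $K_p$ with conductor $m^{O(1)}$. By \cite[Theorem 3.1]{tz}, at least $m^{-O(1)}Y/\log Y$ primes $\ell\le Y$ split completely in $K_1$, provided that $Y\ge m^{O(1)}$. Put $H=2+h(j(E))$.

\begin{lemma}\label{lower2}
We have $H\gtrsim p^{3/4}$. In case {\rm II}, all but $O(1)$ of the primes $\ell<p/4$ that split completely in $K_1$ are inert in $\Q(\sqrt{-p})$.
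\end{lemma}

\begin{proof}
Let $y=(E,B)\in X_0(p)$. Consider the $\gtrsim p$ primes $3<\ell<p/4$ that split completely in $K_1$, and a place $v$ above each. If $E$ is potentially multiplicative at $v$, then $\lambda(v)\in\{\pm1,\pm\ell\}$. By Lemma \ref{types} this happens for $O(1)$ primes, which we discard. For the others, let $\bar E/\F_\ell$ be the reduction after a totally ramified extension, with Frobenius $\pi$ of trace $a$.

In case II, $\theta(v)$ has order dividing $6$. So $a^2\equiv k\ell\bmod p$ with $k\in\{0,1,3,4\}$. This must be an equality, so $a=0$. Thus $-\ell$ is a square modulo $p$, which proves the second claim. The ring $\en\bar E$ has covolume $\asymp\ell$, and its projection to $\Q(\pi)$ lies between $\Z[\pi]$ and $\frac12\Z[\pi]$. So the endomorphisms anticommuting with $\pi$ form a plane lattice of covolume $\asymp\sqrt\ell$. They exchange the two eigenlines of $\pi$ in $\bar E[p]$, so those killing $B$ have index at most $p$. By Minkowski's theorem one of these satisfies $\varphi^2=-pn$ with $0<n\ll\sqrt p$. Thus $y$ meets $\sT_nw_py$ at $v$.

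In case I, we have $a\equiv\zeta\beta+\overline{\zeta\beta}$ modulo a fixed prime above $\fp$. Here $\zeta^{24}=1$, and $\beta\in\mathcal O_L$ has norm $\ell$. Fix $\zeta\notin L$. The solutions $(a,\beta)$ form a lattice of index $p$ in $\Z\times\mathcal O_L$. Those giving an equality lie on a line, and taking norms shows that the others have length $\gg p^{1/8}$. Counting by successive minima, there are $\lesssim p^{7/8}$ solutions of length $O(\sqrt p)$. We discard these primes.

For the others, $\zeta\in L$ and $a=\zeta\beta+\overline{\zeta\beta}$. So $\en\bar E$ is an order of conductor $O(\sqrt p)$ in $L$, and there is an isogeny $\bar E_0\to\bar E$ of degree $n\lesssim\sqrt p$. Thus $y$ meets $\sT_ny'$ at $v$, where $y'$ is $(E_0,E_0[\fp])$ or $(E_0,E_0[\bar\fp])$.

None of these divisors contains $y$, because $E$ has no CM. So each prime contributes $\gtrsim1$ to an intersection number, and Lemma \ref{fricke} i) gives $p\lesssim Hp^{1/4}$.
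\end{proof}

From now on $x=(E,P)\in X_1(p)$, with $P$ a generator of $B$. Let $L$ and $z$ be as in situation I or II, according to the case of Lemma \ref{types}. Put $G=G_L$, and let $G'$ be the subgroup of $G_{LK_1}$ on which $\lambda=\pm\lambda_1$. The character $\pm\lambda_1$ is $G$-invariant, and in case II it equals $\pm\cyc/\lambda_1$. So $G'$ is normal in $G$, of index $\lesssim1$, and each $\tau\in G'$ acts on all $G$-conjugates of $x$ as $\la\lambda_1(\tau)\ra$.

Let $Z$ be the average of the points $\la\lambda_1(\tau)\ra^{-1}\tau z$ for $\tau\in G'$, and let $d$ be their number. In case I we have $d=1$. In case II, the character of $E_0[\fp]$ over the Hilbert class field of $L$ has square $\cyc$, so it is $\pm\lambda_1$. In both cases the $d$ points have distinct $j$-invariants, and $h_L\lesssim d\le h_L$. For $\sigma\in G$ and $T\in\T$, the number $\la\sigma x,Tz'\ra$ is the same for all points $z'$ of $Z$. Moreover $|\fe_0Z|^2\lesssim1/(pd)$. We put
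\[
W=\frac H{Vd}\gtrsim p^{-7/4}.
\]

\begin{lemma}\label{fourth}
For all $\sigma\in G$ we have $\|\gamma(Z,\sigma Z)\|\lesssim1/(pd)$.
\end{lemma}

\begin{proof}
The vector $Z_f$ is the sum of the $z_{f,\chi}$ over the $\lesssim1$ characters with $\chi|_{G'}=\omega_f\circ\lambda_1$. By Proposition \ref{heegner} ii), it suffices to show that $\sum|L'(\frac12,f,\chi)|^2\lesssim p^2$, the sum being over those pairs with $z_{f,\chi}\neq0$.

In case I, fix $\omega_f$ and $\chi$. This gives $\lesssim p$ families of forms of level $q=p$. As $\chi$ is unramified at $\bar\fp$ and cancels the central character, the conductors are $\lesssim p^2$.

In case II, let $\psi=\omega_f^{(p+1)/4}$, so that $\psi^2=\omega_f$. Then $V_f\otimes\psi^{-1}$ belongs to a newform of level $q=p^2$ and trivial character, which arises from at most two $f$. Fixing the character $\chi\psi^{-1}$ of $G/G'$ gives $\lesssim1$ families. Ramification at $p$ is tame, so the conductors are $\ll p^4$.

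In each family, the approximate functional equation bounds $L'(\frac12)$ by an average of sums $\sum_{n\lesssim q}c_na_n/n$. Here $a_n$ is the $n$-th coefficient of the form, and the numbers $|c_n|\lesssim1$ do not depend on the form. The large sieve for newforms of level $q$ and fixed character states that
\[
\sum_{\text{forms}}\Bigl|\sum_{n\le Y}b_n\frac{a_n}{\sqrt n}\Bigr|^2\lesssim(q+Y)\sum_{n\le Y}|b_n|^2 .
\]
(It is dual to the fact that the strip $\operatorname{Im}\tau>1/Y$ covers $X_0(q)$ at most $O(1+Y/q)$ times.) So each family contributes $\lesssim q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
By Proposition \ref{heegner} i), $|\la x_{f,\chi},Z_{f,\chi}\ra|=|x_{f,\chi}|\,|Z_{f,\chi}|$ for all $f$ and $\chi$. Square this and sum over $\chi$. Writing $\mathbb E$ for the average over $\sigma\in G/G'$, we obtain
\begin{equation}\label{rankone}
\mathbb E\,|\gamma(\sigma x,Z)_f|^2=\mathbb E\,\gamma(x,\sigma x)_f\,\overline{\gamma(Z,\sigma Z)_f}\qquad\text{for every }f.
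\end{equation}
By Proposition \ref{equi} and Lemma \ref{lower2}, we can write $\gamma(x,\sigma x)=c_\sigma\fe C_\sigma+T_\sigma$, where
\[
C_\sigma\in\cH,\qquad0\le c_\sigma\deg C_\sigma\ll H/V,\qquad\|T_\sigma\|\lesssim p^{-1/48}H/p .
\]
Moreover $C_1=\Delta$ and $c_1\asymp H/V$. In particular $\|\gamma(x,\sigma x)\|\ll H/p$. So \eqref{rankone} and Lemma \ref{fourth} give $\|\gamma(\sigma x,Z)\|^2\lesssim W$ for all $\sigma$.

Fix representatives of $G/G'$. Choose an odd prime $\ell\lesssim1$ that is inert in $L$ and divides none of the isogeny degrees of the $C_\sigma$. This is possible by Linnik's theorem in case I, and by Lemma \ref{lower2} in case II. The correspondence $R=\la\ell\ra^{-1}\sC_{\ell^2}$ is self-adjoint, of degree $\lesssim1$. We estimate in two ways the number
\[
\Xi=\mathbb E\sum_fR_f\,|\gamma(\sigma x,Z)_f|^2 .
\]

\emph{Upper bound.} By \eqref{rankone} and Lemma \ref{fourth},
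\[
\Xi=\mathbb E\,c_\sigma\la Z,\fe C_\sigma R\,\sigma Z\ra+O(Wp^{-1/50}).
\]
The points of $C_\sigma R\,\sigma Z$ have conductor divisible by $\ell$, so none of them occurs in $Z$. By \eqref{mumford} and the bound for $\fe_0Z$, each term of the average is $\lesssim W/p$.

For $\sigma=1$ we can do better. A point $z'$ of $Z$ is supersingular above $\ell$, where the $\ell$-torsion is the only subgroup scheme of order $\ell^2$. So $Rz'$ reduces to a multiple of $z'$ at every place above $\ell$. As $z'$ is defined over a field unramified at $\ell$, we get $i_\ell(Z,RZ)\ge(\log\ell)/d$. By \eqref{mumford}, the term $\sigma=1$ is at most $-cW$, with $c>0$ absolute. Hence
\begin{equation}\label{negative}
-\Xi\gtrsim W .
\end{equation}

\emph{Lower bound.} Fix $\sigma$, and put $\gamma=\gamma(\sigma x,Z)$ and $T_0=-R\gamma$. The point $\sigma x$ has no CM, so \eqref{mumford} and \eqref{gammaC} apply. For $C\in\cH$ they give
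\begin{equation}\label{onesided}
(\gamma,C),\ -(T_0,C)\ \lesssim\ (dW+W^{1/2})\deg C\ \lesssim\ Wp^{7/8}\deg C .
\end{equation}
Put $a=p^{-7/8}$ and $b=Wp^{9/10}$, so that $a\le b$. Let $T$ be the point nearest to $T_0$ in the polyhedron
\[
\{T\in\T:(T,C)\le\tfrac b4\deg C\ \text{ for all }C\in\cH\}.
\]
Then $T_0=T+\fe D$, where $D$ is a non-negative combination of those $C$ for which equality holds. So $\|T_0\|^2\ge\|T\|^2+\frac b2\deg D$. It follows that $\|T\|^2\lesssim W$ and $\deg D\lesssim p^{-9/10}$.

If $C\in\cH$ does not occur in $D$, then \eqref{onesided} and Lemma \ref{curves} iii) give
\[
-(T,C)\lesssim(Wp^{7/8}+p^{-9/10})\deg C\lesssim bp^{-1/40}\deg C .
\]
Since also $ab=Wp^{1/40}$, the triple $(a,b,T)$ is admissible. We apply Theorem \ref{vojtathm} to $\sigma x$ and the $d$ points of $Z$, with $H'\lesssim1$. Its hypothesis holds, because $t_0\lesssim Wp^{-1/30}$, while $aH/p\gg Wp^{1/8}$ and $b/d\gtrsim Wp^{2/5}$. We obtain $(\gamma,T)\lesssim Wp^{-1/30}$. By \eqref{onesided}, $(\gamma,D)\lesssim Wp^{7/8-9/10}$. Therefore
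\[
-\sum_fR_f|\gamma_f|^2=(\gamma,T)+(\gamma,D)\lesssim Wp^{-1/40}.
\]
Averaging over $\sigma$ contradicts \eqref{negative}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abr} D.~Abramovich. A linear lower bound on the gonality of modular curves. {\em Int. Math. Res. Not.}, 1996.

\bibitem{and} Y.~Andr\'e. Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire. {\em J. Reine Angew. Math.}, 505, 1998.

\bibitem{bd} B.~S. Banwait and M.~Derickx. Towards strong uniformity for isogenies of prime degree. arXiv:2302.08350.

\bibitem{ber} R.~J. Berman. From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit. {\em Math. Z.}, 291, 2019.

\bibitem{bom} E.~Bombieri. Effective Diophantine approximation on $\mathbb G_m$. {\em Ann. Scuola Norm. Sup. Pisa}, 20, 1993.

\bibitem{bf} P.~Bruin and A.~Ferraguti. Strongly modular models of $\Q$-curves. Preprint, arXiv, 2017.

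\bibitem{chen} X.~Chen. The space of K\"ahler metrics. {\em J. Differential Geom.}, 56, 2000.

\bibitem{cu} L.~Clozel and E.~Ullmo. Correspondances modulaires et mesures invariantes. {\em J. Reine Angew. Math.}, 558, 2003.

\bibitem{dr} P.~Deligne and M.~Rapoport. Les sch\'emas de modules de courbes elliptiques. In {\em Lecture Notes in Math.} 349. Springer, 1973.

\bibitem{dw} B.~Dwork and P.~Robba. On natural radii of $p$-adic convergence. {\em Trans. Amer. Math. Soc.}, 256, 1979.

\bibitem{elk} N.~D. Elkies. On elliptic $K$-curves. In {\em Modular curves and abelian varieties}, Progr. Math. 224. Birkh\"auser, 2004.

\bibitem{ell} J.~S. Ellenberg. Galois representations attached to $\Q$-curves and the generalized Fermat equation $A^4+B^2=C^p$. {\em Amer. J. Math.}, 126, 2004.

\bibitem{flw} H.~Feng, K.~Liu, and X.~Wan. Geodesic-Einstein metrics and nonlinear stabilities. arXiv:1710.10243.

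\bibitem{hl} J.~Hoffstein and P.~Lockhart. Coefficients of Maass forms and the Siegel zero. {\em Ann. of Math.}, 140, 1994.

\bibitem{kl} V.~A. Kolyvagin and D.~Yu. Logachev. Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties. {\em Leningrad Math. J.}, 1, 1990.

\bibitem{lv} E.~Larson and D.~Vaintrob. Determinants of subquotients of Galois representations associated with abelian varieties. {\em J. Inst. Math. Jussieu}, 13, 2014.

\bibitem{lf} S.~Le Fourn. Surjectivity of Galois representations associated with quadratic $\Q$-curves. {\em Math. Ann.}, 365, 2016.

\bibitem{maz} B.~Mazur. Rational isogenies of prime degree. {\em Invent. Math.}, 44, 1978.

\bibitem{mom} F.~Momose. Isogenies of prime degree over number fields. {\em Compositio Math.}, 97, 1995.

\bibitem{mor} A.~Moriwaki. Continuity of volumes on arithmetic varieties. {\em J. Algebraic Geom.}, 18, 2009. Numbering as in arXiv:math/0612269.

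\bibitem{mum} D.~Mumford. A remark on Mordell's conjecture. {\em Amer. J. Math.}, 87, 1965.

\bibitem{nek} J.~Nekov\'a\v r. The Euler system method for CM points on Shimura curves. In {\em $L$-functions and Galois representations}, LMS Lecture Note Ser. 320. Cambridge Univ. Press, 2007.

\bibitem{rib2} K.~A. Ribet. Twists of modular forms and endomorphisms of abelian varieties. {\em Math. Ann.}, 253, 1980.

\bibitem{rib} K.~A. Ribet. Abelian varieties over $\Q$ and modular forms. In {\em Algebra and topology 1992}. KAIST, Taej\u on, 1992.

\bibitem{tz} J.~Thorner and A.~Zaman. An explicit bound for the least prime ideal in the Chebotarev density theorem. {\em Algebra Number Theory}, 11, 2017.

\bibitem{tur} G.~C. Turcas. On Serre's uniformity question and the Bombieri--Lang conjecture. arXiv:2612.13015.

\bibitem{voj} P.~Vojta. Siegel's theorem in the compact case. {\em Ann. of Math.}, 133, 1991.

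\bibitem{yzz} X.~Yuan, S.~Zhang, and W.~Zhang. {\em The Gross--Zagier formula on Shimura curves}. Ann. of Math. Stud. 184. Princeton Univ. Press, 2013.

\bibitem{zh1} S.~Zhang. Admissible pairing on a curve. {\em Invent. Math.}, 112, 1993.

\bibitem{zh2} S.~Zhang. Small points and adelic metrics. {\em J. Algebraic Geom.}, 4, 1995.

\end{thebibliography}

\end{document}
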